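\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=5pt,label=\textnormal{(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{quoted}[theorem]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
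\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\dd}{\,d}
\newcommand{\PM}{P\'erez-Marco}
\newcommand{\Mane}{Ma\~n\'e}

\title{Holomorphic dynamics away from critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove holomorphic analogues of the theorems of Denjoy and \Mane.
A compact invariant set without critical points is expanding unless it
contains a non-repelling cycle, a cycle of rotating continua, or an adding
machine of continua. For a univalent map, every compact set which is the
closure of a recurrent orbit is uniquely ergodic. The proofs use Werner's
conformally invariant measure on Jordan curves and a new construction of
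quasi-invariant curves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $f:U\to\C$ be holomorphic on an open set $U\subset\C$, and let
$X\subset U$ be a compact set with
\begin{equation}\label{eq:setting}
 f(X)\subset X,\qquad f'(z)\ne0\quad\text{for all }z\in X.
\end{equation}
Nothing is assumed about $f$ far from $X$. After a change of coordinate, this
covers every compact invariant set without critical points of a rational map
of degree at least two. The set $X$ is \emph{expanding} if $|(f^N)'|>1$ on $X$
for some $N\ge1$. We determine all the obstructions to this property.

Invariant measures are Borel probability measures, and
\[
 \chi(\mu)=\int\log|f'|\dd\mu
\]
is the Lyapunov exponent of $\mu$. A compact set $K$ is called
\emph{univalent} if $f(K)=K$ and $f$ is one-to-one on a neighborhood of $K$.
An \emph{odometer}, or adding machine, is an infinite inverse limit of cyclic
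permutations of finite sets.

\begin{definition}\label{def:types}
Let $K$ be an infinite univalent set on which every orbit is dense.
\begin{enumerate}
\item $K$ is \emph{rotational} if it has finitely many components, and each
component $C$ has the following properties. The set $\Chat\setminus C$
consists of exactly two domains, both with boundary $C$. Some iterate of $f$
preserves $C$ and its two sides, and has an irrational prime end rotation
number on each side.
\item $K$ is \emph{solenoidal} if $\C\setminus K$ is connected, $f$ acts as an
odometer on the space of components of $K$, and the projection onto this space
is one-to-one on a set of full measure for every invariant measure.
\end{enumerate}
\end{definition}

\begin{theorem}[Hyperbolicity]\label{thm:mane}
A compact set $X$ satisfying \eqref{eq:setting} is expanding if and only if
it contains no non-repelling periodic orbit, no rotational set and no
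solenoidal set.
\end{theorem}

This follows from the next three theorems. The first reduces the problem to
invertible dynamics.

\begin{theorem}[Injectivity]\label{thm:inj}
Let $\mu$ be an invariant measure on $X$ without atoms. Then $\chi(\mu)\ge0$.
If $\chi(\mu)=0$, the support of $\mu$ is a univalent set.
\end{theorem}

The other two describe recurrence for univalent maps. They assume no fixed
point, no rotation number and no connectedness.

\begin{theorem}[Unique ergodicity]\label{thm:ue}
Let $K$ be an infinite univalent set, and suppose that $K=\omega(x)$ for some
$x\in K$. Then $f|_K$ has exactly one invariant measure. Moreover, along a
sequence of integers $q\to\infty$,
\begin{equation}\label{eq:rigid}
 \norm{f^q-\id}_K\longrightarrow0,\qquad
 \norm{(f^q)'-1}_K\longrightarrow0.
\end{equation}
\end{theorem}

\begin{theorem}[Minimal sets]\label{thm:min}
Every infinite univalent minimal set is rotational or solenoidal.
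\end{theorem}

In particular, neither a Denjoy Cantor system nor an infinite minimal
subshift occurs as a univalent set. We also obtain the list of measures which
are not hyperbolic repellers.

\begin{corollary}\label{cor:measures}
Let $\mu$ be an ergodic measure on $X$ with $\chi(\mu)\le0$. Either $\mu$ is
carried by a non-repelling periodic orbit, or $\chi(\mu)=0$ and $\mu$ is the
unique invariant measure of a rotational or solenoidal set.
\end{corollary}

All three obstructions in Theorem~\ref{thm:mane} occur; see
Section~\ref{sec:further}. Critical points must be excluded: the postcritical
set of a real quadratic polynomial can be a minimal Cantor set with infinitely
many ergodic measures, all of exponent zero \cite{CR10}.

\bigskip
\textbf{Background on the problem.}

\medskip

In real dimension one these questions have classical answers. By the theorems
of Denjoy \cite{De32} and Schwartz \cite{Sc63}, an infinite minimal set of a
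$C^2$ local diffeomorphism acting invertibly on it is a finite union of
circles. Herman \cite{He79} proved \eqref{eq:rigid} for smooth circle
diffeomorphisms. \Mane\ \cite{Ma85} proved that a compact invariant set of a
$C^2$ map, without critical points or non-repelling cycles, is expanding
unless the dynamics is an irrational rotation. These proofs depend on the
order of the line, through the fact that disjoint intervals have summable
lengths.

For rational maps, \Mane\ \cite{Ma93} proved that a compact invariant subset
of the Julia set, without critical or parabolic points, is expanding unless it
meets the limit set of a recurrent critical point. That theorem is global, and
it gives no information inside such a limit set, which can be the whole Julia
set. Przytycki \cite{Pr93} proved that $\chi(\mu)\ge0$ for measures on the
Julia set of a rational map, so the substance of Theorem~\ref{thm:inj} is the
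case of equality. Possible non-injectivity on the support of a neutral measure
already appears as an obstacle in Herman's work on Siegel boundaries
\cite{He85}.

The closest earlier work is \PM's theory of hedgehogs \cite{PM97,PM18}, and
especially his proof that non-linearizable hedgehogs are uniquely ergodic
\cite{PM26}. There $K$ is a full continuum containing an indifferent fixed
point. The exterior Riemann map produces an analytic circle diffeomorphism,
and the real estimates for that map produce quasi-invariant curves around $K$.
Extensions to Siegel boundaries and to annular continua with irrational
rotation numbers are announced in \cite{PM26}. We take from that paper the plan
of proving that holomorphic Birkhoff sums are almost constant on
quasi-invariant curves, and then concluding by complex approximation.

\medskip

In our setting there is no circle map to start from. Its place is taken by
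Werner's conformally invariant measure on Jordan curves \cite{We08}. A
holomorphic map without critical points preserves this measure locally, and
only a finite mass of curves can change from small to large in one step.
Counting curves by the $\mu$-mass they enclose proves Theorem~\ref{thm:inj}.
Counting the curves that escape within a given time gives a distortion
estimate at closest returns. From that estimate we build quasi-invariant
curves as polygons through the orbit itself.

The use of a finite flux for an infinite conformally natural measure is in the
spirit of Ye's hyperbolic area method for wandering domains \cite{Ye26},
developed in \cite{PRW26,DPU26}. No result from those papers is needed. We do
not know of an earlier use of Werner's measure in iteration theory. Apart from
Werner's theorem, the proofs use only classical complex analysis and plane
topology.

\section{A criterion on two curves}\label{sec:criterion}

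Our quasi-invariant curves need not bound a domain on which the iterates are
defined. The following statement replaces the maximum principle.

\begin{proposition}[Two-curve criterion]\label{prop:criterion}
Let $\gamma_0,\gamma_1$ be closed polygons which are freely homotopic in an
open set $\cN\subset\C$. Suppose that $v$ is holomorphic without zeros on
$\cN$ and that $\int_{\gamma_0}dz/v\ne0$. If $h$ is holomorphic on $\cN$ and
\[
 |h-c_0|\le\varepsilon\ \text{ on }\gamma_0,\qquad
 |h-c_1|\le\varepsilon\ \text{ on }\gamma_1,
\]
then $|c_0-c_1|\le2\varepsilon$.
\end{proposition}

\begin{proof}
Otherwise the closed disks of radius $\varepsilon$ about $c_0$ and $c_1$ are
disjoint. By Runge's theorem there are polynomials $P_k$ converging uniformly
to $1$ on the first and to $0$ on the second. Cauchy's theorem gives
\[
 \int_{\gamma_0}P_k(h)\frac{dz}{v}=\int_{\gamma_1}P_k(h)\frac{dz}{v}.
\]
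Letting $k\to\infty$ yields $\int_{\gamma_0}dz/v=0$, a contradiction.
\end{proof}

\section{The loop measure}\label{sec:loops}

We identify a Jordan curve with the bounded open Jordan domain $D$ that it
encloses. The diameter of a set $E$ is written $|E|$.

\begin{quoted}[Werner {\cite[Theorem 1]{We08}}]\label{input:werner}
There is a nonzero measure $W$ on the set of Jordan domains with the following
properties.
\begin{enumerate}
\item If $\phi$ is univalent on $B$, where $B$ is a disk or $\C$, then
$D\mapsto\phi(D)$ carries the restriction of $W$ to $\{\overline D\subset B\}$
to the restriction of $W$ to $\{\overline D\subset\phi(B)\}$.
\item For $0<r<R$, the set $\{D\subset B(0,R):|D|\ge r\}$ has finite measure.
\end{enumerate}
\end{quoted}

Werner states (b) for one pair $r<R$; the other pairs follow by translation
and scaling. The measure is obtained from outer boundaries of Brownian loops,
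but only (a) and (b) will be used. The conditions that $D$ contain a given
closed disk, or that $\overline D$ lie in a given open set, are measurable.
All sets below are obtained from these by countable operations.

\begin{lemma}[Scaling]\label{lem:scaling}
After multiplying $W$ by a constant, we have
\begin{equation}\label{eq:log}
 W\{D\ni z:\ r<|D|\le R\}=\log(R/r)
\end{equation}
for all $z$ and $0<r<R$. There are $c_0>0$ and $C_0>1$ such that, for all $z$
and $r$,
\begin{equation}\label{eq:round}
 W\{D:\ B(z,r)\subset D\subset B(z,C_0r)\}=c_0.
\end{equation}
\end{lemma}

\begin{proof}
Restrict $W$ to $\{D\ni z\}$ and take its image under $D\mapsto|D|$. This is a
locally finite measure on $(0,\infty)$, invariant under dilations and
independent of $z$. It is therefore a multiple of $dr/r$. The multiple is not
zero, since every $D$ contains a rational point.

Countably many sets $\{B(z,r)\subset D\subset B(z,Cr)\}$ cover all Jordan
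domains. One of them has positive measure, and this measure is finite.
Invariance under similarities gives \eqref{eq:round}.
\end{proof}

Suppose that $f$ is $\Lambda$-bi-Lipschitz on $B(z,\rho)$. Then its image
contains $B(f(z),\rho/\Lambda)$. For $0<\delta\le\rho/(4\Lambda)$, put
\[
 \cA_z(\delta)=\{D\ni z:|D|\le\delta\},\qquad
 \cB_z(\delta)=\{D\ni z:|D|<\rho,\ |f(D)|\le\delta\}.
\]
Both families have infinite measure, but their symmetric difference has finite
measure.

\begin{lemma}[The derivative as a flux]\label{lem:derivative}
We have
\[
 \int\bigl(\one_{\cA_z(\delta)}-\one_{\cB_z(\delta)}\bigr)\dd W=\log|f'(z)|.
\]
\end{lemma}

\begin{proof}
The map $f$ is a measure-preserving bijection from $\cB_z(\delta)$ onto
$\cA_{f(z)}(\delta)$. By \eqref{eq:log}, for $\delta'<\delta$ both
$\cA_z(\delta)\setminus\cA_z(\delta')$ and
$\cB_z(\delta)\setminus\cB_z(\delta')$ have measure $\log(\delta/\delta')$.
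Hence the integral does not depend on $\delta$.

Write $\lambda=|f'(z)|$. Given $\eta>0$, for small $\delta$ we have
\[
 \cA_z(e^{-\eta}\delta/\lambda)\subset\cB_z(\delta)
 \subset\cA_z(e^{\eta}\delta/\lambda).
\]
By \eqref{eq:log}, the integral differs from $\log\lambda$ by at most $\eta$.
\end{proof}

\section{Zero exponent and injectivity}\label{sec:inj}

Let $\mu$ be an invariant measure on $X$ without atoms, and put $K=\supp\mu$.
Then $f(K)=K$. Choose $\rho$ and $\Lambda$ so that $f$ is
$\Lambda$-bi-Lipschitz on $B(z,\rho)$ for every $z\in K$. Set
$\delta=\rho/(4\Lambda)$ and
\[
 \cA=\bigcup_{z\in K}\cA_z(\delta),\qquad \cB=\bigcup_{z\in K}\cB_z(\delta).
\]
Members of $\cB$ have diameter at most $\rho/4$. A domain in the symmetric
difference of $\cA$ and $\cB$ meets $K$ and has diameter between
$\delta/\Lambda$ and $\Lambda\delta$, so this symmetric difference has finite
measure. Lemma~\ref{lem:derivative} and Fubini's theorem give
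\begin{equation}\label{eq:exponent}
 \int\mu(D)\,(\one_\cA-\one_\cB)(D)\dd W(D)=\chi(\mu).
\end{equation}
For $E\in\cA$, let $\Pi(E)=\{D\in\cB:f(D)=E\}$.

\begin{lemma}[Transport]\label{lem:transport}
The members of $\Pi(E)$ are finite in number, pairwise disjoint, and of
positive $\mu$-measure. They cover $K\cap f^{-1}(E)$, and hence
\begin{equation}\label{eq:additive}
 \mu(E)=\sum_{D\in\Pi(E)}\mu(D).
\end{equation}
For every nonnegative measurable function $\Phi$ on $\cB$,
\begin{equation}\label{eq:transport}
 \int_\cB\Phi\dd W=\int_\cA\sum_{D\in\Pi(E)}\Phi(D)\dd W(E).
\end{equation}
\end{lemma}

\begin{proof}
Two members of $\Pi(E)$ at distance less than $\rho/2$ lie in one disk on
which $f$ is injective, so they coincide. This gives disjointness and
finiteness. Each member is open and meets $\supp\mu$. If $z\in K$ and
$f(z)\in E$, then $\overline E\subset f(B(z,\rho))$, and the corresponding
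preimage of $E$ belongs to $\Pi(E)$ and contains $z$. Invariance of $\mu$ now
gives \eqref{eq:additive}.

Split $\cB$ into finitely many measurable parts, each consisting of domains
with closure in a single disk $B(z,\rho)$, $z\in K$. Applying
Theorem~\ref{input:werner}(a) to each part gives \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
For $t>0$ and $s\ge0$, put
\[
 G_t(s)=\max(ts-1,0)=ts-\min(ts,1).
\]
Since $\mu$ has no atoms, $G_t(\mu(D))=0$ whenever $|D|$ is small enough. So
this function of $D$ is integrable on $\cA$ and on $\cB$. Define
\[
 J_t=\int G_t(\mu(D))\,(\one_\cA-\one_\cB)(D)\dd W(D).
\]
The second expression for $G_t$ and \eqref{eq:exponent} give
\begin{equation}\label{eq:upper}
 J_t\le t\chi(\mu)+W(\cB\setminus\cA).
\end{equation}
On the other hand, \eqref{eq:transport} gives
\[
 J_t=\int_\cA\Bigl(G_t(\mu(E))-\sum_{D\in\Pi(E)}G_t(\mu(D))\Bigr)\dd W(E).
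\]
The function $G_t$ is convex and vanishes at $0$. By \eqref{eq:additive}, the
integrand is therefore nonnegative. For fixed $E$ and large $t$ it equals
$\#\Pi(E)-1$.

Thus $J_t\ge0$ for every $t$, and \eqref{eq:upper} gives $\chi(\mu)\ge0$. If
$\chi(\mu)=0$, Fatou's lemma gives
\begin{equation}\label{eq:overlap}
 \int_\cA\bigl(\#\Pi(E)-1\bigr)\dd W(E)\le W(\cB\setminus\cA)<\infty.
\end{equation}
Suppose that two distinct points of $K$ have the same image $z$. As $f$ is
injective on each member of $\cB$, we have $\#\Pi(E)\ge2$ for every
$E\in\cA_z(\delta)$. This family has infinite measure by \eqref{eq:log},
contrary to \eqref{eq:overlap}.

Hence $f$ is injective on $K$. Being locally injective there, it is injective
on a neighborhood of $K$.
\end{proof}

\section{Stable points}\label{sec:stable}

From here to the end of Section~\ref{sec:minimal}, $K$ is an infinite univalent
set and $x\in K$ satisfies $\omega(x)=K$. Choose $\rho>0$ so small that $f$
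and its inverse branch $f^{-1}$ are defined and univalent near the closure of
\[
 V=\{z:\dist(z,K)<\rho\},
\]
and are $\Lambda$-bi-Lipschitz on each disk $B(z,\rho)$, $z\in K$. Positive
and negative iterates are taken along orbits which stay in $V$.

\begin{definition}
A point of $K$ is \emph{stable} if it has a neighborhood whose forward images
all lie in $V$, or whose backward images all lie in $V$.
\end{definition}

\begin{quoted}[Self-maps of a bounded domain {\cite[Theorem 5.2]{Mi06}}]
\label{input:selfmaps}
Let $g$ be a holomorphic self-map of a bounded domain, with a recurrent point
which is not fixed. Then either $g$ has finite order, or it is conformally
conjugate to an irrational rotation of a disk, a punctured disk or an annulus.
\end{quoted}

\begin{proposition}[The stable case]\label{prop:stable}
If $K$ contains a stable point, then it is a cycle of disjoint analytic Jordan
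curves. Near each curve, the return map is conformally conjugate to an
irrational rotation.
\end{proposition}

\begin{proof}
By Baire's theorem we may choose $x$ so that its forward and backward limit
sets both equal $K$. Replacing $f$ by $f^{-1}$ if necessary, suppose that $K$
meets the interior $S$ of the set of points whose forward orbit stays in $V$.
Then $f(S)\subset S$, and $S$ contains an iterate $y$ of $x$.

Let $\Delta$ be the component of $S$ containing $y$. Since $y$ is recurrent,
there is a least $s\ge1$ with $f^s(\Delta)\subset\Delta$, and the returns of
$y$ to $\Delta$ occur at multiples of $s$. So $y$ is a non-periodic recurrent
point of $f^s:\Delta\to\Delta$. By Theorem~\ref{input:selfmaps} this map is an
irrational rotation. The closure of the $f^s$-orbit of $y$ is an analytic
circle, and $K$ is the union of its images.
\end{proof}

Theorems~\ref{thm:ue} and~\ref{thm:min} are immediate for such a cycle of
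curves. \emph{We assume from now on that $K$ has no stable point.}

\section{A closest return estimate}\label{sec:return}

A set $E$ meeting $K$ is called \emph{$(\delta,N)$-small} if, for all
$|j|\le N$, the map $f^j$ is defined on $E$ and $|f^j(E)|\le\delta$. We always
take $\delta\le\rho/(4\Lambda)$. As before, $\cA$ denotes the family of Jordan
domains which meet $K$ and have diameter at most $\delta$.

\begin{lemma}[Sublinear escape]\label{lem:escape}
For fixed $\delta$,
\[
 W\{D\in\cA:\ D\text{ is not $(\delta,N)$-small}\}=o(N)\qquad(N\to\infty).
\]
\end{lemma}

\begin{proof}
Let $\cE_k$ be the set of $D$ such that $D,f(D),\ldots,f^k(D)$ belong to $\cA$
and $f^{k+1}(D)$ does not. Members of $\cE_0$ have diameter at least
$\delta/\Lambda$, so $W(\cE_0)<\infty$. The map $f$ is injective on $\cA$ and
preserves $W$. Therefore
\[
 W(\cE_k)=W\{E\in\cE_0:\ f^{-1}(E),\ldots,f^{-k}(E)\in\cA\}.
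\]
The sets on the right decrease with $k$. Their intersection is empty, because
a member would contain a stable point. Hence $W(\cE_k)\to0$, and
$\sum_{k<N}W(\cE_k)=o(N)$. The same argument applies to $f^{-1}$.
\end{proof}

For a non-periodic point $y\in K$, put
\[
 \ell_m(y)=\min_{1\le j\le m}|f^j(y)-y|.
\]

\begin{proposition}[Space around closest returns]\label{prop:space}
Fix $L\ge1$ and $\delta>0$. For all sufficiently large $m$ and every
non-periodic $y\in K$, the disk $B(y,L\ell_m(y))$ is $(\delta,Lm)$-small.
\end{proposition}

\begin{proof}
Put $M=16L+1$ and $y_i=f^i(y)$ for $0\le i\le m$. Let $r_i$ be the distance
from $y_i$ to the nearest of the other $m$ points, and define
\[
 \cF_i=\{D:\ B(y_i,Mr_i)\subset D\subset B(y_i,C_0Mr_i)\}.
\]
By \eqref{eq:round}, $W(\cF_i)=c_0$. We bound the overlap of these families,
with constants $C_1,C_2$ independent of $y$ and $m$.

The disks $B(y_i,r_i/2)$ are disjoint. Comparing areas, at most $C_1$ indices
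satisfy $2C_0Mr_i>\delta$. For the other indices, $\cF_i\subset\cA$. If
$D\in\cF_i$, then $y_i\in D$ and $r_i\ge|D|/(2C_0M)$. So a given $D$ belongs
to at most $C_2$ of the families. It follows that
\[
 W\Bigl(\cA\cap\bigcup_i\cF_i\Bigr)\ge\frac{c_0(m-C_1)}{C_2}.
\]
By Lemma~\ref{lem:escape}, for large $m$ some $\cF_i$ contains a
$(\delta,(L+1)m)$-small domain. The disk $B(y_i,Mr_i)$ is then
$(\delta,(L+1)m)$-small as well.

Let $k<k'$ be the two indices formed by $i$ and its nearest neighbor. Then
$|y_{k'}-y_k|=r_i$, and $B=B(y_k,16Lr_i)$ lies in $B(y_i,Mr_i)$. The map
$f^{-k}$ is univalent on $B$. With $\lambda=|(f^{-k})'(y_k)|$, Koebe's growth
and covering theorems give
\[
 \ell_m(y)\le|y_{k'-k}-y|\le4\lambda r_i,\qquad
 f^{-k}(B)\supset B(y,4L\lambda r_i).
\]
Thus $B(y,L\ell_m(y))\subset f^{-k}(B)$, and the latter set is
$(\delta,Lm)$-small because $k\le m$.
\end{proof}

\section{Returns in rescaled coordinates}\label{sec:rescale}

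Consider a sequence $m\to\infty$. Suppose that non-periodic points $y\in K$,
complex numbers $u$ and integers $j$ depend on $m$ and satisfy
\begin{equation}\label{eq:admissible}
 0<|u|\le C\ell_m(y),\qquad |j|\le Cm
\end{equation}
for a fixed $C$. In the coordinate $z=y+uw$, the map $f^j$ becomes
\[
 T_j(w)=\frac{f^j(y+uw)-y}{u}.
\]
By Proposition~\ref{prop:space}, $T_j$ and $T_{-j}$ are univalent on disks
about $0$ whose radii tend to infinity. Koebe's distortion theorem gives
\begin{equation}\label{eq:affine}
 \frac{f^j(y+uw)-f^j(y)}{u\,(f^j)'(y)}\longrightarrow w
\end{equation}
locally uniformly on $\C$.

\begin{lemma}[Returns are almost isometries]\label{lem:isometry}
Along a subsequence, $T_j$ converges locally uniformly either to $\infty$ or
to a map $w\mapsto\lambda w+b$ with $|\lambda|=1$. In the second case $T_{-j}$
converges to the inverse map.
\end{lemma}

\begin{proof}
If $T_j$ does not tend to $\infty$, then along a subsequence there are bounded
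points $w_m$ with $T_j(w_m)$ bounded. The derivatives $T_j'(w_m)$ and
$T_{-j}'(T_j(w_m))$ are reciprocal. Exchanging $j$ and $-j$ if necessary, we
may assume that $T_j'(w_m)\to\lambda$ with $|\lambda|\le1$. By Koebe's theorem,
a subsequence of $T_j$ converges to a map $\lambda w+b$.

Suppose that $|\lambda|<1$. For large $R$ and $m$, the map $f^j$ then sends
$B(y,R|u|)$ into itself. This disk is $(\delta,|j|)$-small by
Proposition~\ref{prop:space}, so all its images in one time direction lie in
$V$. This makes $y$ stable, a contradiction. Thus $|\lambda|=1$, and Koebe's
theorem applies to $T_{-j}$ too.
\end{proof}

Iterates commute, and hence so do their finite limits in a common coordinate.
If $\alpha(w)=\lambda w+1$ commutes with $\beta(w)=\lambda'w+b$, then
\begin{equation}\label{eq:commute}
 \lambda'-1=b(\lambda-1),\qquad \beta(w)-w=b\bigl(\alpha(w)-w\bigr).
\end{equation}
Write $v_j(z)=f^j(z)-z$ for the displacement of $f^j$.

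\begin{lemma}[Choice of two return times]\label{lem:times}
There is a sequence of pairs of integers $q<n$, with $q\to\infty$, such that
$(f^q)'(x)\to1$ and
\begin{equation}\label{eq:times}
 |v_q(x)|\le100\,|v_j(x)|\quad(1\le j<n),\qquad
 |v_n(x)|\le\tfrac1{100}|v_q(x)|.
\end{equation}
\end{lemma}

\begin{proof}
Call $q$ a \emph{record} if $|v_q(x)|<|v_j(x)|$ for $1\le j<q$. There are
infinitely many records, since $x$ is recurrent and not periodic. We first
find records with $(f^q)'(x)\to1$.

Apply Lemma~\ref{lem:isometry} along the records, with $m=q$, $y=x$ and
$u=v_q(x)$. A subsequence of $T_q$ converges to $\alpha(w)=\lambda w+1$ with
$|\lambda|=1$. If $\lambda=1$, we are done. Otherwise $\alpha$ is a rotation.
Given $0<\eta<1$, fix $k\ge1$ with $|\alpha^k(0)|<\eta$, and let $q'$ be the
last record not exceeding $kq$. Since $T_{kq}\to\alpha^k$, a subsequence of
$T_{q'}$ converges to an isometry $\lambda'w+b$ with $|b|\le\eta$. By
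\eqref{eq:commute}, $|\lambda'-1|\le2\eta$. Here $q'\ge q$ and
$\lambda'=\lim(f^{q'})'(x)$. As $\eta$ is arbitrary, the required records
exist.

For each of them, let $n$ be the least positive integer with
$|v_n(x)|\le|v_q(x)|/100$. Then $n>q$, and \eqref{eq:times} holds.
\end{proof}

\section{Quasi-invariant polygons}\label{sec:polygons}

Fix the sequence of pairs $(q,n)$ from Lemma~\ref{lem:times}. We discard
finitely many pairs whenever needed. The symbol $o(1)$ denotes a quantity
which tends to zero along this sequence, uniformly in all points and indices
under consideration.

We shall show that \eqref{eq:times} persists along the entire orbit of $x$.
The functions to be controlled form the family
\[
 \cH=\{v_q/v_j:1\le j<n\}\cup\{v_n/v_q,\ (f^q)'\}.
\]

\begin{definition}
A non-periodic point $y\in K$ is \emph{good} for $(q,n)$ if
\begin{equation}\label{eq:good}
 \Bigl|\frac{v_q(y)}{v_j(y)}\Bigr|\le200\quad(1\le j<n),\qquad
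 \Bigl|\frac{v_n(y)}{v_q(y)}\Bigr|\le\frac1{50},\qquad
 |(f^q)'(y)-1|\le\frac1{100}.
\end{equation}
\end{definition}

For a good point $y$ and $0\le k\le n$, put $u_k=(f^k)'(y)\,v_q(y)$. Let
$B_k(y)$ be the disk $|w|<3$ in the coordinate
\begin{equation}\label{eq:chart}
 z=f^k(y)+u_kw.
\end{equation}

\begin{lemma}[Local constancy]\label{lem:local}
There is $\varepsilon=o(1)$ such that, for every good $y$ and $0\le k\le n$:
\begin{enumerate}
\item $B_k(y)$ is $(\varepsilon,3n)$-small;
\item on $B_k(y)$, in the coordinate \eqref{eq:chart}, the maps $f^q$, $f^n$
and $f^{-n}$ differ by less than $1/25$ from $w+1$, $w$ and $w$ respectively;
\item every $h\in\cH$ is holomorphic on $B_k(y)$ and satisfies
$|h-h(y)|\le\varepsilon$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in \eqref{eq:good} gives \eqref{eq:admissible} with
$m=n-1$ and $u=u_0$. By \eqref{eq:affine}, the map $f^k$, read from the
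coordinate of index $0$ to that of index $k$, tends to the identity locally
uniformly. In particular $B_k(y)\subset f^k(B(y,4|u_0|))$, and (a) follows
from Proposition~\ref{prop:space}.

For (b) and (c), take an arbitrary sequence of good points $y$ and of indices
$k$ and $1\le j\le n$. It suffices to obtain the estimates along a subsequence.
By Lemma~\ref{lem:isometry}, we may assume that $f^q$, $f^n$ and $f^j$ have
limits, finite or infinite, in the coordinate of index $0$. They commute with
$f^k$, so they have the same limits in the coordinate of index $k$.

The limit of $f^q$ is $\alpha(w)=\lambda w+1$, with $|\lambda-1|\le1/100$.
Thus $|\alpha(w)-w-1|\le3/100$ for $|w|\le3$. This proves (b) for $f^q$ and
(c) for $(f^q)'$.

If $f^j$ tends to $\infty$, then $j<n$, the function $v_j$ has no zero on
$B_k(y)$, and $v_q/v_j$ tends to $0$ uniformly there and at $y$. Otherwise
$f^j$ tends to an isometry $\beta$, with $b=\beta(0)=\lim v_j(y)/v_q(y)$. By
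\eqref{eq:commute}, $v_j/v_q$ tends to the constant $b$ uniformly on $B_k(y)$.
Since $|b|\ge1/200$ when $j<n$, this proves (c).

Finally, for $j=n$ we have $|b|\le1/50$. For $|w|\le3$, \eqref{eq:commute}
gives
\[
 |\beta^{-1}(w)-w|=|\beta(w)-w|\le\tfrac1{50}\cdot\tfrac{103}{100}<\tfrac1{25}.
\]
This completes (b).
\end{proof}

Put
\[
 p=\gcd(q,n),\qquad I=\{0,p,2p,\ldots,n-p\}.
\]
For $k\in I$, let $k^+$ be whichever of $k+q$ and $k+q-n$ belongs to $I$. The
map $k\mapsto k^+$ is a cyclic permutation of $I$. For $y\in K$, let
$\gamma(y)$ be the closed oriented polygon whose edges join $f^k(y)$ to
$f^{k^+}(y)$. It is not required to be simple. For good $y$, put
\[
 \cN(y)=\bigcup_{k\in I}B_k(y).
\]

\begin{lemma}[The polygon of a good point]\label{lem:polygon}
Let $y$ be good. Then $v_q$ has no zero on $\cN(y)$, and the polygons
$\gamma(y)$ and $\gamma(f^n(y))$ are freely homotopic in $\cN(y)$. At every
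point of an edge of $\gamma(y)$, the edge makes an angle less than $\pi/4$
with $v_q$. Consequently
\begin{equation}\label{eq:period}
 \re\int_{\gamma(y)}\frac{dz}{v_q}>0.
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinate \eqref{eq:chart} and Lemma~\ref{lem:local}(b). The edge of
index $k$ joins $0$ to a point within $2/25$ of $1$, while
$|v_q/u_k-1|<1/25$ throughout $B_k(y)$. This proves the assertions about zeros
and angles, and hence \eqref{eq:period}.

The map $f^n$ moves both endpoints of this edge by less than $1/25$. So the
edges of index $k$ of the two polygons lie in the convex set $B_k(y)$, and the
linear homotopy stays in $\cN(y)$.
\end{proof}

\begin{proposition}[Propagation]\label{prop:propagation}
All the points $x_i=f^{in}(x)$, $i\ge0$, are good, and
\[
 |h(x_i)-h(x)|\le2\varepsilon\qquad(h\in\cH,\ i\ge0).
\]
\end{proposition}

\begin{proof}
We may assume that $3\varepsilon<1/200$ and $|(f^q)'(x)-1|<1/200$. By
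\eqref{eq:times}, $x_0=x$ is good. Suppose that $x_0,\ldots,x_i$ are good.

By Lemma~\ref{lem:polygon}, $\gamma(x_0)$ and $\gamma(x_i)$ are freely
homotopic in $\cN(x_0)\cup\dots\cup\cN(x_i)$, and $v_q$ has no zero on this
set. Every $h\in\cH$ is holomorphic there. It is within $\varepsilon$ of
$h(x_0)$ on $\gamma(x_0)$, and within $\varepsilon$ of $h(x_i)$ on
$\gamma(x_i)$. Proposition~\ref{prop:criterion} and \eqref{eq:period} give
$|h(x_i)-h(x)|\le2\varepsilon$.

Since $x_{i+1}\in B_0(x_i)$, it follows that
$|h(x_{i+1})-h(x)|\le3\varepsilon$. Comparing \eqref{eq:times} with
\eqref{eq:good}, we see that $x_{i+1}$ is good.
\end{proof}

\begin{remark}
Lemma~\ref{lem:local} alone would give an error $i\varepsilon$ after $i$
steps. The two-curve criterion prevents the errors from accumulating, so that
one pair $(q,n)$ controls the orbit for all time.
\end{remark}

\section{Uniform recurrence and holomorphic averages}\label{sec:averages}

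\begin{proposition}[Uniform recurrence]\label{prop:recurrence}
The functions $v_q$, $v_{-q}$, $v_n$ and $(f^q)'-1$ tend to zero uniformly on
$K$.
\end{proposition}

\begin{proof}
Each point $z$ of the forward orbit of $x$ is the center of a disk $B_k(x_i)$
with $0\le k<n$. By Lemma~\ref{lem:local}, this disk has diameter at most
$\varepsilon$ and contains $f^q(z)$ and $f^n(z)$. The same lemma and
Proposition~\ref{prop:propagation} give
$|(f^q)'(z)-(f^q)'(x)|\le3\varepsilon$. These bounds extend to $K$ by density.
Finally, $\norm{v_{-q}}_K=\norm{v_q}_K$.
\end{proof}

Let $\varphi$ be holomorphic near $K$. For $0\le r<p$, define
\[
 S_r\varphi=\frac pn\sum_{k\in I}\varphi\circ f^{k+r},\qquad
 A_n\varphi=\frac1p\sum_{r=0}^{p-1}S_r\varphi
           =\frac1n\sum_{j=0}^{n-1}\varphi\circ f^j.
\]
Let $Y$ be the closure of the forward orbit of $x$ under $f^p$. Then
$K=Y\cup f(Y)\cup\dots\cup f^{p-1}(Y)$.

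\begin{proposition}[Holomorphic averages]\label{prop:averages}
For fixed $\varphi$, and uniformly in $r$,
\begin{equation}\label{eq:partial}
 S_r\varphi=S_r\varphi(x)+o(1)\quad\text{on }Y\cup\cN(x).
\end{equation}
Moreover,
\begin{equation}\label{eq:full}
 \norm{A_n\varphi-A_n\varphi(x)}_K\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
Let $y$ be good and $k\in I$. By Lemma~\ref{lem:local}(a), $S_r\varphi$ is
holomorphic on $B_k(y)$ and has oscillation $o(1)$ there. At the centers of
these disks,
\[
 S_r\varphi(f^k(y))-S_r\varphi(y)
 =\frac pn\sum_{j\in I,\ j<k}
 \bigl(\varphi(f^{n+j+r}(y))-\varphi(f^{j+r}(y))\bigr)=o(1),
\]
because $\norm{v_n}_K\to0$. Hence $S_r\varphi=S_r\varphi(y)+o(1)$ on $\cN(y)$.

Apply Proposition~\ref{prop:criterion} to $\gamma(x)$ and $\gamma(x_i)$, as in
the proof of Proposition~\ref{prop:propagation}. It gives
$S_r\varphi(x_i)=S_r\varphi(x)+o(1)$, uniformly in $i$. The sets $\cN(x_i)$
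cover the forward $f^p$-orbit of $x$, so \eqref{eq:partial} follows.

Averaging over $r$ gives $A_n\varphi=A_n\varphi(x)+o(1)$ on $Y$. The
cancellation used above also gives $A_n\varphi\circ f^r=A_n\varphi+o(1)$ on
$K$, for $0\le r<p$. This proves \eqref{eq:full}.
\end{proof}

\section{Unique ergodicity}\label{sec:ue}

To pass to continuous functions we need some control of the complement of $K$.
Call a component $\Omega$ of $\Chat\setminus K$ \emph{thin} if
$\overline\Omega\subset V$, and \emph{wide} otherwise. A wide component
contains a disk of radius $\rho$, so there are only finitely many.

If $\Omega$ is thin, then $f(\Omega)$ is a domain disjoint from $K$ whose
boundary lies in $K$. It is therefore a component of $\Chat\setminus K$, and
so is $f^{-1}(\Omega)$. A \emph{thin cycle} is a periodic orbit of thin
components. Let $\cC$ be the family of components that belong to no thin
cycle.

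\begin{lemma}[Complementary components]\label{lem:components}
The family $\cC$ is finite, and $K=\bigcup_{\Omega\in\cC}\partial\Omega$. In
particular, $K$ has empty interior.
\end{lemma}

\begin{proof}
Suppose that $\Omega,f(\Omega),f^2(\Omega),\ldots$ are all thin. Then $v_q$ is
holomorphic near $\overline\Omega$. By Proposition~\ref{prop:recurrence} and
the maximum principle, $v_q\to0$ on $\Omega$. Hence $f^q(\Omega)=\Omega$ for
large $q$, and $\Omega$ belongs to a thin cycle. The same holds for $f^{-1}$.

Each thin member of $\cC$ therefore lies in a finite chain of thin components
$\Omega_1,\ldots,\Omega_k$, with $f(\Omega_i)=\Omega_{i+1}$ and with
$f^{-1}(\Omega_1)$ and $f(\Omega_k)$ wide. As $f$ is injective, the chain is
determined by $f(\Omega_k)$. Thus $\cC$ is finite.

The set $\Chat\setminus\bigcup_{\Omega\in\cC}\Omega$ consists of $K$ and the
thin cycles. It is invariant and contained in $V$. A point of $K$ in its
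interior would be stable, so every point of $K$ lies on the boundary of a
member of $\cC$.
\end{proof}

\begin{quoted}[Rational approximation {\cite[Chapters II and VIII]{Ga69}}]
\label{input:approx}
Let $E\subset\C$ be compact, and suppose that each point of $E$ lies on the
boundary of a component of $\C\setminus E$. Then the rational functions with
poles off $E$ are dense in $C(E)$. If $\C\setminus E$ is connected, the
polynomials are dense.
\end{quoted}

Indeed, every such boundary point is a peak point for rational functions, and
Bishop's peak point criterion applies. The last sentence follows by Runge's
theorem.

\begin{proof}[Proof of Theorem~\ref{thm:ue}]
Proposition~\ref{prop:recurrence} gives \eqref{eq:rigid}. Let $\mu$ and $\nu$
be invariant measures on $K$. If $\varphi$ is holomorphic near $K$, then
\eqref{eq:full} gives
\[
 \int\varphi\dd\mu-\int\varphi\dd\nu
 =\int A_n\varphi\dd\mu-\int A_n\varphi\dd\nu\longrightarrow0.
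\]
By Lemma~\ref{lem:components} and Theorem~\ref{input:approx}, such functions
are dense in $C(K)$. Hence $\mu=\nu$. An invariant measure exists by
compactness.
\end{proof}

\section{Minimal sets}\label{sec:minimal}

Suppose now that $K$ is minimal, and let $\mu$ be its invariant measure. The
set $K$ contains no periodic point.

\begin{lemma}[The space of components]\label{lem:odometer}
The action of $f$ on the space of components of $K$ is a finite cycle or an
odometer.
\end{lemma}

\begin{proof}
A clopen subset of $K$ is at positive distance from its complement in $K$. By
Proposition~\ref{prop:recurrence}, it is preserved by $f^q$ for large $q$.
Every finite clopen partition is therefore refined by a finite clopen
partition which $f$ permutes. By minimality this permutation is cyclic. The
space of components is the inverse limit of these partitions.
\end{proof}

\subsection{Finitely many components}

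\begin{proposition}\label{prop:rotational}
If $K$ has finitely many components, it is rotational.
\end{proposition}

\begin{proof}
Pass to an iterate and to one component, so that $K$ is connected. By
Proposition~\ref{prop:stable} we may still assume that there is no stable
point. Every iterate of $f$ is minimal on $K$, since otherwise $K$ would split
into finitely many disjoint compact sets.

Each component $\Omega$ of $\Chat\setminus K$ is simply connected. Let $\phi$
be a conformal map onto $\Omega$ from $\D$ if $\Omega$ is bounded, and from
$\Chat\setminus\overline\D$, fixing $\infty$, otherwise. The image by $\phi$ of
a narrow collar of the unit circle is connected and lies in $V$. So $f$ sends
it into a single component $f_*\Omega$. The map $f_*$ is a bijection, with
inverse $(f^{-1})_*$, and it agrees with $f$ on thin components.

Let $\cC'\supset\cC$ be obtained by adding finitely many thin cycles to $\cC$,
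and let $k$ be its cardinality. It is invariant under $f_*$. Choose an iterate
$g$ of $f$ such that $g_*$ fixes each member of $\cC'$.

For $\Omega\in\cC'$, the map $H=\phi^{-1}\circ g\circ\phi$ is univalent on a
collar, and $|H(w)|\to1$ as $|w|\to1$. By reflection it extends to an
orientation-preserving analytic circle diffeomorphism, as in \cite{PM97}.
Suppose that $H^l(\zeta)=\zeta$ with $|\zeta|=1$ and $l\ge1$. As $w\to\zeta$
radially, the hyperbolic distance between $w$ and $H^l(w)$ stays bounded. By
Koebe's theorem, $g^l(\phi(w))-\phi(w)\to0$. Any accumulation point of
$\phi(w)$ is then a periodic point in $K$, which is impossible. So the rotation
number of $H$ is irrational.

We now count fixed points. On the collar,
\[
 g(\phi(w))-\phi(w)=-w\Bigl(1-\frac{H(w)}w\Bigr)\Phi(H(w),w),\qquad
 \Phi(a,b)=\frac{\phi(a)-\phi(b)}{a-b}.
\]
The function $\Phi$ extends continuously, without zeros, to the square of the
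domain of $\phi$. This square is simply connected, so $\Phi$ has a continuous
logarithm. Since $H$ has no fixed point on the unit circle, $1-H(w)/w$ has
positive real part near that circle. Thus $g-\id$ has winding number $1$ along
the positively oriented curve $\phi(\{|w|=t\})$, for $t\ne1$ close to $1$.

These $k$ curves bound an arbitrarily small neighborhood of the compact
invariant set $\Chat\setminus\bigcup_{\Omega\in\cC'}\Omega$. One of them is
the outer boundary. By the argument principle, $g$ has exactly
\[
 1-(k-1)=2-k
\]
fixed points in this neighborhood. Hence $k\le2$. Since $\cC'$ may include any
finite set of components, $\Chat\setminus K$ has at most two components. Take
$\cC'$ to consist of all of them. The invariant set is then $K$, near which
$g$ has no fixed point, so $k=2$.

The boundary of each of the two components is a nonempty closed $g$-invariant
subset of $K$. It is therefore equal to $K$.
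\end{proof}

\begin{remark}
The two rotation numbers coincide, with compatible orientations. Otherwise the
theorem of Barge and Gillette \cite{BG91} would give periodic points in $K$.
\end{remark}

\subsection{Infinitely many components}

In this case the space of components is an odometer, and no component of $K$
is periodic.

\begin{lemma}\label{lem:full}
The set $\C\setminus K$ is connected.
\end{lemma}

\begin{proof}
Suppose that $\Omega$ belongs to a thin cycle of period $s$. We saw in the
proof of Lemma~\ref{lem:components} that $f^q\to\id$ on $\Omega$, so every
point of $\Omega$ is recurrent under $f^s$. This map cannot have finite order,
because $\partial\Omega\subset K$ contains no periodic point. By
Theorem~\ref{input:selfmaps}, $\partial\Omega$ has at most two components. They
lie in periodic components of $K$, a contradiction. So there are no thin
cycles, and $\C\setminus K$ has finitely many components.

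If $K$ separates the plane, then so does one of its components. By Alexander
duality, so do all the images of that component, and any $l$ of them cut the
plane into at least $l+1$ domains. Each of these domains contains a component
of $\C\setminus K$, since $K$ has empty interior. For large $l$ this is a
contradiction.
\end{proof}

Thus $K$ has a neighborhood $V_1\subset V$ which is a finite union of disjoint
Jordan domains. This allows us to fill in the quasi-invariant polygons.

\begin{lemma}[A periodic center]\label{lem:center}
For each pair $(q,n)$ there is $a\in V_1$ with $f^p(a)=a$ such that, for every
fixed polynomial $P$ and uniformly in $0\le r<p$,
\begin{equation}\label{eq:center}
 S_rP=P(f^r(a))+o(1)\quad\text{on }Y.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:polygon}, consecutive edges of $\gamma(x)$ are never
opposite. Following $\gamma(x)$ until it first meets itself, we obtain a simple
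closed polygon $\Gamma$ whose oriented edges make angles less than $\pi/4$
with $v_q$. Let $\Delta$ be its interior.

Lemma~\ref{lem:local}(a) gives $f^j(\Gamma)\subset V_1$ for $0\le j\le3n$. By
induction on $j$, the map $f^j$ is univalent near $\overline\Delta$ and sends
$\Delta$ onto the interior of $f^j(\Gamma)$, which lies in $V_1$.

The winding number of $v_q$ along $\Gamma$ equals the turning number of
$\Gamma$. By Hopf's Umlaufsatz and the argument principle, $v_q$ has exactly
one zero $a$ in $\Delta$. The point $f^n(a)$ is also a zero of $v_q$, and it
lies inside $f^n(\Gamma)$. By Lemma~\ref{lem:local}(b), the segments
$[z,f^n(z)]$, $z\in\Gamma$, lie in $\cN(x)$, where $v_q$ does not vanish. So
$\Gamma$ and $f^n(\Gamma)$ have the same winding number about $f^n(a)$. It
follows that $f^n(a)\in\Delta$, and hence $f^n(a)=a$. Together with
$f^q(a)=a$, this gives $f^p(a)=a$.

By \eqref{eq:partial} and the maximum principle, $S_rP=S_rP(x)+o(1)$ on
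$\Delta$. At the point $a$ we have $S_rP(a)=P(f^r(a))$. A second use of
\eqref{eq:partial} gives \eqref{eq:center}.
\end{proof}

\begin{proposition}\label{prop:solenoidal}
If $K$ has infinitely many components, it is solenoidal.
\end{proposition}

\begin{proof}
Only the assertion about the measure remains. Since $K$ is minimal, the sets
$f^r(Y)$ are minimal for $f^p$. The distinct ones form a finite clopen
partition of $K$. Let $\mu_r$ be the normalized restriction of $\mu$ to
$f^r(Y)$, and put $a_r=f^r(a)$. The measure $\mu_0$ is $f^p$-invariant and
$\mu_r=f^r_*\mu_0$. Integrating \eqref{eq:center} against $\mu_0$ gives
\begin{equation}\label{eq:multiplicative}
 \int P\dd\mu_r=P(a_r)+o(1)
\end{equation}
for every fixed polynomial $P$.

Given $\eta>0$, Theorem~\ref{input:approx} provides a polynomial $P$ with
$|P(z)-\bar z|\le\eta$ on $K$. Applying \eqref{eq:multiplicative} to $z$, $P$
and $zP$, we get
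\[
 \int(z-a_r)\bigl(P(z)-\bar a_r\bigr)\dd\mu_r(z)=o(1).
\]
Therefore
\[
 \int|z-a_r|^2\dd\mu_r(z)\le|V|\,\eta+o(1),
\]
uniformly in $r$. The function $z$ is thus a limit in $L^2(\mu)$ of locally
constant functions on $K$. So it agrees almost everywhere with a Borel function
on the space of components. This says that the projection is one-to-one on a
set of full measure.
\end{proof}

Propositions~\ref{prop:stable}, \ref{prop:rotational} and
\ref{prop:solenoidal} prove Theorem~\ref{thm:min}.

\section{Hyperbolicity}\label{sec:hyperbolicity}

We return to a general set $X$ satisfying \eqref{eq:setting}.

\begin{proof}[Proof of Corollary~\ref{cor:measures}]
An ergodic measure with an atom is carried by a periodic orbit, which is
non-repelling when $\chi(\mu)\le0$. Suppose that $\mu$ has no atom. By
Theorem~\ref{thm:inj}, $\chi(\mu)=0$ and $K=\supp\mu$ is an infinite univalent
set. By ergodicity, $\omega(x)=K$ for almost every $x\in K$.

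Theorem~\ref{thm:ue} shows that $\mu$ is the only invariant measure on $K$.
Every nonempty closed invariant subset of $K$ carries an invariant measure, so
it contains $\supp\mu$. Hence $K$ is minimal, and Theorem~\ref{thm:min}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mane}]
A non-repelling periodic orbit is not expanding. Neither is a rotational or
solenoidal set, by \eqref{eq:rigid}.

Conversely, suppose that $X$ is not expanding. For each $N$ choose $z_N\in X$
with $|(f^N)'(z_N)|\le1$. Any weak limit of the measures
\[
 \frac1N\sum_{j=0}^{N-1}\delta_{f^j(z_N)}
\]
is invariant. Its exponent is at most zero, because $\log|f'|$ is continuous
on $X$. Some ergodic component also has exponent at most zero, and
Corollary~\ref{cor:measures} applies to it.
\end{proof}

\section{Further results}\label{sec:further}

\textbf{Hedgehogs and other univalent sets.}

\medskip

On a univalent set, Theorem~\ref{thm:inj} applies to both $f$ and $f^{-1}$. So
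every invariant measure without atoms has exponent zero, and every ergodic
measure is carried by a periodic orbit, a rotational set or a solenoidal set.

A non-linearizable hedgehog is full and has empty interior, so it contains no
rotational set. It is uniformly recurrent along pairs of coprime times, so it
contains no solenoidal set. Its only periodic point is the fixed point. These
three properties are proved in \cite{PM97,PM26}, and with the preceding
paragraph they give back the main theorem of \cite{PM26}.

\medskip
\textbf{Boundaries of Siegel disks.}

\medskip

Let $\Delta$ be an invariant Siegel disk, relatively compact in $U$, with no
critical point on its boundary. Harmonic measure from the center is invariant
and ergodic, has no atoms, and has support $\partial\Delta$. Its exponent is
zero because $\log|f'|$ is harmonic near $\overline\Delta$. By
Corollary~\ref{cor:measures}, $f$ is injective, minimal and uniquely ergodic on
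$\partial\Delta$. For univalent maps, the unique ergodicity is announced in
\cite{PM26}. Ch\'eritat's example \cite{Ch11}, in which $\partial\Delta$ is a
pseudo-circle, shows that a rotational set need not consist of Jordan curves.

\medskip
\textbf{Polynomials and entire functions.}

\medskip

Let $f$ be entire, and let $\Omega$ be the bounded side of a component of a
rotational set. An iterate of $f$ maps Jordan curves in $\Omega$ close to
$\partial\Omega$ homeomorphically onto such curves. By the argument principle
it is an automorphism of $\Omega$. Its rotation number is irrational, so
$\Omega$ lies in a Siegel disk. Thus, for a nonlinear entire function, a compact
invariant subset of the Julia set without critical points is expanding unless
it contains an indifferent cycle, the boundary of a Siegel disk, or a
solenoidal set. No condition on the singular values is needed.

\medskip
\textbf{Existence of solenoidal sets.}

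\medskip

The infinitely renormalizable quadratic polynomials of Douady and Hubbard,
described in \cite[\S3]{Mi00}, have periodic orbits in the small Julia sets of
every level which stay at a definite distance from the critical point. A
Hausdorff limit $X$ of these orbits satisfies \eqref{eq:setting}. It lies in
the cycles of small Julia sets of all levels, so it is not expanding, by a
theorem of Levin and Przytycki \cite{LP21}. These polynomials have no
non-repelling cycle in the plane, and hence no Siegel disk. By
Theorem~\ref{thm:mane}, $X$ contains a solenoidal set. This obstruction, which
is absent from the real theorem of \Mane, therefore occurs already in the
quadratic family.

\end{document}
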